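\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\YES}{\textsc{Yes}}
\newcommand{\A}{\mathbf{A}}\newcommand{\B}{\mathbf{B}}\newcommand{\C}{\mathbf{C}}
\newcommand{\K}{\mathbf{K}}\newcommand{\X}{\mathbf{X}}\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Rot}{\mathbf{R}}\newcommand{\W}{\mathbf{W}}
\newcommand{\N}{\mathbb{N}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\F}{\mathbb{F}}\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\BA}{BA}\DeclareMathOperator{\SDA}{SDA}\DeclareMathOperator{\SSDA}{SSDA}
\DeclareMathOperator{\PCSP}{PCSP}\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\dom}{dom}
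\DeclareMathOperator{\cone}{cone}\DeclareMathOperator{\enc}{enc}\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Approximate Graph Colouring, Towers, and Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the hierarchy combining linear programming with linear Diophantine equations needs $\Theta(n)$ levels to solve approximate graph colouring on $n$-vertex graphs. The bound persists when semidefinite constraints and singleton pruning are added, and it is part of a dichotomy for all strongly connected templates. We also prove that each constant level of the original hierarchy fails to tell $3$-colourable graphs from graphs that need polynomially many colours.
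\end{abstract}

\section{Introduction}

Fix integers $3\leq c\leq d$. In \emph{approximate graph colouring} (AGC), one has to tell $c$-colourable graphs from graphs that are not even $d$-colourable. The question of its complexity goes back to Garey and Johnson~\cite{GJ}. Until recently, NP-hardness was known only for $d\leq 2c-1$~\cite{BBKO} and for $d<\binom{c}{\lfloor c/2\rfloor}$~\cite{KOWZ}. It is now known for all $c$ and $d$. Fei, Minzer, and Wang~\cite{FMW} proved the $4$-to-$1$ conjecture, which suffices by~\cite{GS,KOWZ}, and a preprint of OpenAI~\cite{OAI} gives a direct reduction from Label Cover. Efficient algorithms use far more colours than these results exclude: the recent algorithm of Deguchi, Kawarabayashi, Yoneda, and Yoneda~\cite{DKYY} uses $O(n^{0.1537})$ colours on $3$-colourable graphs with $n$ vertices.

AGC belongs to the class of \emph{promise constraint satisfaction problems}. For digraphs $\X$ and $\A$, write $\X\to\A$ if there is a \emph{homomorphism}, i.e., a map $V(\X)\to V(\A)$ sending edges to edges. A \emph{template} is a pair of finite digraphs with $\A\to\B$, and $\PCSP(\A,\B)$ asks to distinguish inputs with $\X\to\A$ from inputs with $\X\not\to\B$. By a \emph{graph} we mean a symmetric loopless digraph. Taking the cliques $\K_c$ and $\K_d$ gives AGC, and taking arbitrary non-bipartite graphs gives \emph{approximate graph homomorphism}.

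The strongest general-purpose algorithms for these problems couple a convex relaxation with a system of linear equations over $\Z$. Coupling the Sherali--Adams hierarchy with such a system gives the $\BA$ hierarchy, whose first level is due to Brakensiek, Guruswami, Wrochna, and \v{Z}ivn\'y~\cite{BGWZ}. Using the Lasserre hierarchy instead gives the $\SDA$ hierarchy~\cite{CZsda,CNP}. One gains further power by \emph{singleton pruning}: fix a partial assignment, run the relaxation, discard the assignment if the relaxation rejects, and repeat. The cohomological consistency algorithm of \'O~Conghaile~\cite{OC} is of this kind.

Ciardo and \v{Z}ivn\'y~\cite{CZ} proved that, for all fixed $3\leq c\leq d$, no constant level of $\BA$ solves $\PCSP(\K_c,\K_d)$. They later showed that the $\SDA$ relaxation fails on approximate graph homomorphism~\cite{CZsda}. Linear lower bounds on the level have been obtained by restricting either the number of colours or the algorithm. Chan, Ng, and Peng~\cite{CNP} proved one for $\SDA$ when $c\geq4$ and $d<\binom{c}{\lfloor c/2\rfloor}$; see also~\cite{CN}. For all $c$ and $d$, linear bounds are known for local consistency~\cite{AD,CZper} and, by work of Conneryd, Ghannane, and Pang~\cite{CGP}, for cohomological consistency. These two algorithms have no convex component. Indeed, the random regular graphs of large degree used in~\cite{CGP} are refuted by a semidefinite program~\cite{BKM}, and by a sublinear level of the Sherali--Adams hierarchy~\cite{OS}. The reductions in~\cite{FMW,OAI} enlarge the instance polynomially, so they do not preserve linear levels.

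\paragraph{Contributions}
We strengthen the theorem of~\cite{CZ} in both of its parameters.

First, we determine the level. For all fixed $3\leq c\leq d$, the $\BA$ hierarchy needs $\Theta(n)$ levels to solve $\PCSP(\K_c,\K_d)$. The lower bound holds even for $\SDA$ with singleton pruning, so one family of instances fools all the algorithms above. It extends to a classification of the templates $(\A,\B)$ with $\A$ strongly connected: either the second level of $\BA$ solves the problem, or all these hierarchies need a linear level. Every approximate graph homomorphism problem is of the second kind.

Second, we let the number of colours grow. We show that any fixed level of $\BA$ regards \emph{every} graph of large enough girth as $3$-colourable. Hence it accepts graphs with chromatic number $n^{\Omega(1)}$. For $c=3$, the fooling instances of~\cite{CZ} and~\cite{CGP} have chromatic number $O(\log n)$.

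For the first result, we convert a layered constraint system into a graph by the geometric method of~\cite{OAI}. The main new ingredient is a layered system of \emph{linear} size that fools semidefinite and integer relaxations simultaneously, even after conditioning. The second result rests on a reconstruction theorem for signed distributions on the colourings of a forest. Apart from classical theorems, the proofs are self-contained.

\section{Overview of results and techniques}
\label{sec:overview}

Let $W$ and $\Sigma$ be finite sets. A \emph{$k$-family} $\lambda$ on $(W,\Sigma)$ assigns a rational number $\lambda(h)$ to each partial map $h$ from $W$ to $\Sigma$ with $|\dom h|\leq k$, in such a way that $\lambda(\emptyset)=1$ and
\[
\lambda(h)=\sum_{a\in\Sigma}\lambda(h\cup\{w\mapsto a\})\qquad\text{whenever }|\dom h|<k\text{ and }w\notin\dom h.
\]
Its \emph{support} is $\supp\lambda=\{h:\lambda(h)\neq0\}$. The family is \emph{integral} or \emph{nonnegative} if all its values are. It is \emph{semidefinite} if it is nonnegative and its \emph{moment matrix} $(\lambda(g\cup h))_{g,h}$ is positive semidefinite. Here $g$ and $h$ have domains of size at most $k/2$, and the entry is $0$ if they conflict.

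Let $\X,\A$ be digraphs and let $k\geq2$. A \emph{partial homomorphism} is a homomorphism from an induced subdigraph of $\X$ to $\A$. We have $\BA^k(\X,\A)=\YES$ if there are a nonnegative $k$-family $\lambda$ and an integral $k$-family $\nu$ on $(V(\X),V(\A))$ such that $\supp\nu\subseteq\supp\lambda$ and $\supp\lambda$ consists of partial homomorphisms.\footnote{In~\cite{CZ}, the variables are indexed by pairs of tuples $(\mathbf x,\mathbf a)$. Give such a pair the weight of the map $x_i\mapsto a_i$ if this map is well defined, and weight $0$ otherwise.} Requiring $\lambda$ to be semidefinite gives $\SDA^k$, up to conventions that change $k$ by a constant factor. The singleton version is as follows.

\begin{defn}
A \emph{$k$-witness} on $(W,\Sigma)$ is a nonempty set $\cH$ of partial maps with domains of size at most $k$ such that, for each $h\in\cH$, there are a semidefinite $k$-family $\lambda$ and an integral $k$-family $\nu$ with
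\[
\lambda(h)=1\qquad\text{and}\qquad\supp\nu\subseteq\supp\lambda\subseteq\cH.
\]
We write $\SSDA^k(\X,\A)=\YES$ if some $k$-witness on $(V(\X),V(\A))$ consists of partial homomorphisms.
\end{defn}

Note that both $\lambda$ and $\nu$ are the point mass at $h$ on $\dom h$. Thus acceptance by $\SSDA^k$ implies acceptance by $\SDA^k$, by $\BA^k$, and by cohomological $k$-consistency. An algorithm of this kind \emph{solves} $\PCSP(\A,\B)$ if every $\X$ that it accepts satisfies $\X\to\B$. On $n$-vertex inputs $\BA^n$ accepts only if $\X\to\A$, so our main result is optimal up to the value of $\eps$.

\begin{thm}\label{thm:main}
For all $3\leq c\leq d$ there is $\eps>0$ such that, for all large $n$, some $n$-vertex graph $\X\not\to\K_d$ satisfies $\SSDA^{\lfloor\eps n\rfloor}(\X,\K_c)=\YES$. In particular, the least level of $\BA$ that solves $\PCSP(\K_c,\K_d)$ on $n$-vertex inputs is $\Theta(n)$.
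\end{thm}

The \emph{period} of a strongly connected digraph with at least one edge is the greatest common divisor of the lengths of its closed walks. Let $\vec\C_p$ be the digraph on $\Z_p$ with edges $(j,j+1)$.

\begin{thm}\label{thm:dichotomy}
Let $\A\to\B$, where $\A$ is strongly connected with period $p$.
\begin{enumerate}
\item[(i)] If $\vec\C_p\to\B$, then $\BA^2$ solves $\PCSP(\A,\B)$.
\item[(ii)] Otherwise, there is $\eps>0$ such that, for all large $n$, some $n$-vertex digraph $\X\not\to\B$ satisfies $\SSDA^{\lfloor\eps n\rfloor}(\X,\A)=\YES$.
\end{enumerate}
\end{thm}

A non-bipartite component of a graph has period $1$, and $\vec\C_1$ is a loop. So (ii) covers approximate graph homomorphism. Our last result concerns growing numbers of colours.

\begin{thm}\label{thm:poly}
For every non-bipartite graph $\A$ and every $k\geq2$ there is $\gamma>0$ such that, for all large $n$, some $n$-vertex graph $\X$ with chromatic number at least $n^\gamma$ satisfies $\BA^k(\X,\A)=\YES$.
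\end{thm}

We do not determine the trade-off between these two regimes. Our $\eps$ comes from Ramsey's theorem, and our exponent is $\gamma=2^{-O(k)}$ for fixed $\A$. We also do not know whether Theorem~\ref{thm:poly} holds for $\SDA^k$.

\paragraph{Organisation of the paper}
Theorems~\ref{thm:main} and~\ref{thm:dichotomy} are proved in three steps: we build a layered constraint system, we study Lipschitz functions on tori attached to it, and we discretise the tori to a digraph. Theorem~\ref{thm:poly} has an independent proof. Sections~\ref{ov:towers}--\ref{ov:forests} state the outcome of each of these four parts and deduce the theorems above. Section~\ref{sec:prelim} collects some tools, and Sections~\ref{sec:towers}--\ref{sec:forests} give the remaining proofs in the same order.

\subsection{Towers}\label{ov:towers}

Write $[K]=\{1,\dots,K\}$. An \emph{$(r,K,\Delta,n)$-tower} consists of disjoint \emph{floors} $V_0,\dots,V_r$ with $|V_j|=\Delta^jn$ and, for all $j\in[r]$ and $\kappa\in[K]$, a $\Delta$-to-one map $V_j\to V_{j-1}$ written $v\mapsto v\kappa$. The pair $(v,\kappa)$ is an \emph{arc} from $v$ down to $v\kappa$. Following a string $\omega\in[K]^j$ from $v\in V_j$ leads to a vertex $v\omega\in V_0$. We set $N(v)=\{v\omega:\omega\in[K]^j\}$.

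A \emph{labelled tower} also has a finite alphabet $\Sigma$ and, for each $v\in V_j$, a nonempty set $M_v$ of maps $[K]^j\to\Sigma$, called \emph{labels}. We require that $M_v=\Sigma$ for $v\in V_0$ and that, for each arc $e=(v,\kappa)$, the formula $\pi_e(u)(\omega)=u(\kappa\omega)$ defines a map $\pi_e:M_v\to M_{v\kappa}$. If $h$ is a partial map from $V_0$ to $\Sigma$ defined on $N(v)$, we write $h[v]$ for the map $\omega\mapsto h(v\omega)$.

\begin{defn}
A labelled tower is \emph{$k$-plausible} if there is a $k$-witness $\cH$ on $(V_0,\Sigma)$ such that $h[v]\in M_v$ whenever $h\in\cH$ and $N(v)\subseteq\dom h$. It is \emph{$\sigma$-unpredictable} if, for each $i\in[r]$, all labels $u_v\in M_v$ ($v\in V_i$), and all maps $g_{v'}:[K]^{i-1}\to\Sigma$ ($v'\in V_{i-1}$),
\[
\Pr\big[u_v(\kappa\omega)=g_{v\kappa}(\omega)\big]\leq\sigma,
\]
where $v\in V_i$, $\kappa\in[K]$, and $\omega\in[K]^{i-1}$ are uniform and independent.
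\end{defn}

The first property says that the hierarchy believes in a consistent labelling of the whole tower. The second says that not even two consecutive floors come close to having one.

\begin{thm}\label{thm:tower}
For all $r\in\N$ and $\sigma>0$ there are $K,\Delta,\Sigma$, and $\eps>0$ such that, for all large $n$, some labelled $(r,K,\Delta,n)$-tower over $\Sigma$ is $\sigma$-unpredictable and $\lfloor\eps n\rfloor$-plausible.
\end{thm}

Layered systems are usually built from products of an instance~\cite{DGKR,OAI}, which costs a polynomial in size. We stack sparse random linear systems instead. Linear systems fool semidefinite programs~\cite{Gri,Sch,Tul}, but integer relaxations refute them. Following an idea of Berkholz and Grohe~\cite{BG}, we therefore take a disjunction of two systems, of characteristics $2$ and $3$. A single global disjunction can be defeated by singleton pruning~\cite{LP}, so each vertex of the tower gets a disjunction of its own.

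\subsection{Tori}\label{ov:tori}

Let $\T=\R/\Z$ with its usual distance, and give each torus $\T^M$ the supremum distance. For $x\in\T^M$ and $\vartheta\in\T$, the point $x+\vartheta$ is obtained by adding $\vartheta$ to every coordinate. A function $f:\T^M\to\R$ is \emph{balanced} if $\int_\T f(x+\vartheta)\,d\vartheta=0$ for all $x$.

Given a labelled tower, choose $v_r\in V_r$ and $\kappa_r,\dots,\kappa_1\in[K]$ uniformly and independently, and set $v_{j-1}=v_j\kappa_j$. Let $\pi_j:M_{v_r}\to M_{v_j}$ be the composition of the maps $\pi_e$ along this path. Choose independent uniform vectors $z_j\in[0,1)^{M_{v_j}}$ for $0\leq j\leq r$. Each vector of \emph{amplitudes} $t\in[0,1]^r$ then gives a random point
\begin{equation}\label{eq:point}
x_t=z_0\circ\pi_0+\sum_{j=1}^r t_j\,(z_j\circ\pi_j)\pmod 1\qquad\text{of }\T^{M_{v_r}}.
\end{equation}

\begin{thm}\label{thm:tori}
For all $L\geq1$ and $0<\delta<1$ there are $r\in\N$, $\sigma>0$, and a finitely supported distribution on $[0,1]^r$ with the following property. Take a $\sigma$-unpredictable labelled tower with floors $V_0,\dots,V_r$, and balanced $L$-Lipschitz functions $f_v:\T^{M_v}\to[-1,1]$ such that
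\begin{equation}\label{eq:compat}
|f_v(x\circ\pi_e)-f_{v\kappa}(x)|\leq\sigma\qquad\text{for all arcs }e=(v,\kappa)\text{ and all }x\in\T^{M_{v\kappa}}.
\end{equation}
If $t$ is drawn from the distribution, independently of the other choices, then $\E f_{v_r}(x_t)^2\leq\delta$.
\end{thm}

This is a version of the soundness analysis in~\cite{OAI}. The points~\eqref{eq:point}, the geometric distribution of the amplitudes, and the use of minimax and Ramsey's theorem to select floors all come from that work. We give a full proof because our hypothesis on the layers is different. In it, an elementary bound on oscillations replaces the junta theorem and the alignment lemma of~\cite{OAI}.

\subsection{Fooling the hierarchy}\label{ov:fool}

For $1\leq b\leq\ell-2$, let $\Rot_{\ell,b}$ be the loopless digraph on $\Z_\ell$ with edges $(j,j+b)$ and $(j,j+b+1)$. It is a discrete model of a rotation of the circle. Combining Theorems~\ref{thm:tower} and~\ref{thm:tori} gives fooling instances for these digraphs.

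\begin{thm}\label{thm:core}
For all $1\leq b\leq\ell-2$ and $0<\delta<1$ there are $\eps>0$ and $D$ such that, for all large $n$, there is a loopless $n$-vertex digraph $\X$ with degrees at most $D$ in which every set of more than $\delta n$ vertices spans an edge, and $\SSDA^{\lfloor\eps n\rfloor}(\X,\Rot_{\ell,b})=\YES$.
\end{thm}

To reach other templates we use iterated line digraphs, as in~\cite{KOWZ,CZ}. Let $\W_i(\X)$ have as vertices the walks $(x_1,\dots,x_i)$ of $\X$, with an edge from $(x_1,\dots,x_i)$ to $(x_2,\dots,x_{i+1})$ for each walk $(x_1,\dots,x_{i+1})$. Thus $\W_1(\X)=\X$. Colouring each vertex by the set of colours of its outgoing edges shows that
\begin{equation}\label{eq:HE}
\W_{i+1}(\X)\to\K_d\quad\text{implies}\quad\W_i(\X)\to\K_{2^d};
\end{equation}
see~\cite{HE}. Below, $\times$ denotes the product in which a pair is an edge if it is an edge in both coordinates.

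\begin{prop}\label{prop:walk}
If $\A$ is strongly connected with period $p$, then $\W_i(\Rot_{\ell,1})\times\vec\C_p\to\A$ for some $i\geq1$ and $\ell\geq3$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:core} to $\Rot_{3,1}=\K_3$ with $\delta<1/d$. Then $\X\not\to\K_d$. Adding the reverse of each edge makes $\X$ a graph without changing its partial homomorphisms to $\K_3$. A witness for $\K_3$ is also a witness for $\K_c$, as families can be extended by zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
(i) There is a homomorphism $\varphi:\A\to\vec\C_p$, given by the length modulo $p$ of any walk from a fixed vertex. Let $\nu$ be an integral $2$-family supported on partial homomorphisms from $\X$ to $\A$. Set $\psi(x)=\sum_a\nu(x\mapsto a)\varphi(a)\in\Z_p$. For an edge $(x,y)$,
\[
\psi(y)-\psi(x)=\sum_{\dom h=\{x,y\}}\nu(h)\big(\varphi(h(y))-\varphi(h(x))\big)=\sum_{\dom h=\{x,y\}}\nu(h)=1.
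\]
Hence $\X\to\vec\C_p\to\B$.

(ii) Take $i$, $\ell$, and a homomorphism $\varphi$ from Proposition~\ref{prop:walk}, and let $d=|V(\B)|^p$. Let $\Y$ be an $m$-vertex digraph given by Theorem~\ref{thm:core} for $\Rot_{\ell,1}$. Its chromatic number is at least $1/\delta$. By~\eqref{eq:HE}, we can fix $\delta$, in terms of $i$ and $d$ only, so that $\W_i(\Y)\not\to\K_d$. Let $\X=\W_i(\Y)\times\vec\C_p$.

Suppose that $\psi:\X\to\B$ is a homomorphism, and colour each walk $w$ by the map $\psi(w,\cdot):\Z_p\to V(\B)$. This uses at most $d$ colours, so some edge of $\W_i(\Y)$ is monochromatic. Its colour is a homomorphism $\vec\C_p\to\B$, a contradiction.

A partial homomorphism $h$ from $\Y$ to $\Rot_{\ell,1}$ defined on a walk $w$ gives $(w,j)$ the value $\varphi(h(w),j)$. This rule respects an edge of $\X$ as soon as $h$ is defined on the at most $i+1$ vertices involved. Local rules of this kind preserve acceptance (Lemma~\ref{lem:transfer}), so $\SSDA^k(\X,\A)=\YES$ for some $k=\Omega(m)$. Finally, $\X$ has at most $pD^im$ vertices. Take $m=\lfloor n/(pD^i)\rfloor$ and pad $\X$ with isolated vertices, on which the rule is constant.
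\end{proof}

\subsection{Forests}\label{ov:forests}

Let $\C_\ell$ be the undirected cycle on $\Z_\ell$. For a constant level of $\BA$, no special construction of instances is needed.

\begin{thm}\label{thm:girth}
Fix an odd $\ell\geq3$. For each $k\geq2$ there is $g=2^{O(k)}$ such that $\BA^k(\X,\C_\ell)=\YES$ for every graph $\X$ of girth greater than $g$.
\end{thm}

Small subgraphs of $\X$ are forests, and the uniform distributions on their colourings are nearly consistent with each other. Decay of correlations along trees is a familiar source of Sherali--Adams solutions~\cite{CMM}. Here we need exact consistency, no violated edge, and an integral solution too, with no bound on the degrees of $\X$. We obtain all three from Proposition~\ref{prop:extension}, which reconstructs a signed distribution on the colourings of a forest from compatible marginals.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
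The graph $\A$ contains an odd cycle $\C_\ell$. Take $g$ from Theorem~\ref{thm:girth}. By a theorem of Erd\H{o}s~\cite{Erd}, for all large $n$ there is an $n$-vertex graph $\X$ with girth greater than $g$ and chromatic number at least $n^{1/(3g)}$. It is accepted by $\BA^k$ for $\C_\ell$, and hence for $\A$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Local rules}

Let $\cH$ be a $k$-witness and let $h\in\cH$. By considering a nonnegative family supported in $\cH$ with $\lambda(h)=1$, we see that all restrictions of $h$ lie in $\cH$, and that $h$ extends within $\cH$ to any larger domain of size at most $k$.

\begin{lem}\label{lem:transfer}
Let $\cH$ be a $k$-witness on $(W,\Sigma)$, let $\X,\A$ be digraphs, and let $1\leq R\leq k/2$. Suppose that each $x\in V(\X)$ has a set $N_x\subseteq W$ of size at most $R$ and a map $\Phi_x:\Sigma^{N_x}\to V(\A)$. Suppose also that each edge $(x,y)$ has a set $N_{xy}\supseteq N_x\cup N_y$ of size at most $R$ such that $(\Phi_x(h|_{N_x}),\Phi_y(h|_{N_y}))$ is an edge of $\A$ for all $h\in\cH$ with domain $N_{xy}$. Then $\SSDA^{\lfloor k/R\rfloor}(\X,\A)=\YES$.
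\end{lem}
\begin{proof}
For $S\subseteq V(\X)$ with $|S|\leq k/R$, let $N_S=\bigcup_{x\in S}N_x$, and combine the maps $\Phi_x$ into $\Phi_S:\Sigma^{N_S}\to V(\A)^S$. Let $\cH'$ consist of all $\Phi_S(h)$ with $h\in\cH$ and $\dom h=N_S$. If $(x,y)$ is an edge inside $S$, the restriction of $h$ to $N_x\cup N_y$ extends within $\cH$ to $N_{xy}$. So $\cH'$ consists of partial homomorphisms.

Given $\Phi_S(h)\in\cH'$, take the families $\lambda,\nu$ for $h$ and push them forward along the maps $\Phi_T$. This gives a nonnegative family $\lambda'$ with $\lambda'(\Phi_S(h))=1$ and an integral family $\nu'$. No cancellation occurs in $\lambda'$, so $\supp\nu'\subseteq\supp\lambda'\subseteq\cH'$. If $M$ is the moment matrix of $\lambda$, that of $\lambda'$ is $Z^\top MZ$, where $Z_{g,g'}=1$ if $\dom g=N_{\dom g'}$ and $\Phi_{\dom g'}(g)=g'$, and $Z_{g,g'}=0$ otherwise. Hence $\lambda'$ is semidefinite.
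\end{proof}

\subsection{Affine families}

The next lemma is the standard argument of~\cite{Gri,Sch}.

\begin{lem}\label{lem:affine}
Let $\F$ be a finite field of characteristic $p$. For each $T\subseteq W$ with $|T|\leq2k$, let $Q_T\subseteq\F^T$ be a nonempty affine subspace, and suppose that $Q_T$ projects onto $Q_S$ whenever $S\subseteq T$. Then the uniform distributions on the $Q_T$ with $|T|\leq k$ form a semidefinite $k$-family with values in $\Z[1/p]$.
\end{lem}
\begin{proof}
Surjective affine maps preserve uniform distributions, and $|Q_T|$ is a power of $p$. It remains to check semidefiniteness. Let $\chi$ be a character of the additive group $\F^W$ that depends only on a set $T$ of at most $2k$ coordinates. Its mean $\E\chi$ over $Q_T$ does not depend on the choice of $T$. It has modulus $1$ if $\chi$ is constant on $Q_T$, and it is $0$ otherwise.

For characters depending on at most $k/2$ coordinates, write $\chi\sim\chi'$ if $\E(\chi\overline{\chi'})\neq0$. Any three of them fit in a common $T$. Hence $\sim$ is an equivalence relation and, in the class of $\chi_0$, we have $\E(\chi\overline{\chi'})=\E(\chi\overline{\chi_0})\,\overline{\E(\chi'\overline{\chi_0})}$. So the matrix $(\E(\chi\overline{\chi'}))$ is block diagonal with positive semidefinite blocks. The indicator of a partial map with at most $k/2$ points in its domain is a linear combination of these characters, and the result follows.
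\end{proof}

\subsection{Oscillations}

For a continuous $G:\T^M\to\R$ and a set $J\subseteq M$ with indicator $\mathbf1_J$, let
\[
\osc_JG(x)=\max_{\vartheta,\vartheta'\in\T}|G(x+\vartheta\mathbf1_J)-G(x+\vartheta'\mathbf1_J)|.
\]

\begin{lem}\label{lem:osc}
Let $G$ be $L$-Lipschitz, let $x\in\T^M$ be uniform, and set $w_u=\E|\partial_uG(x)|$ for $u\in M$. Then $\sum_uw_u\leq L$, and $\E\osc_JG(x)\leq\sum_{u\in J}w_u$ for all $J\subseteq M$.
\end{lem}
\begin{proof}
By Rademacher's theorem, $G$ is differentiable almost everywhere. As we use the supremum distance, $\sum_u|\partial_uG|\leq L$ at each point of differentiability. For almost every $x$ we have $\osc_JG(x)\leq\int_\T\sum_{u\in J}|\partial_uG(x+\vartheta\mathbf1_J)|\,d\vartheta$. Now take expectations.
\end{proof}

\section{Towers}\label{sec:towers}

We prove Theorem~\ref{thm:tower}. Given $r$ and $\sigma$, fix an integer $K\geq\max(2,4/\sigma)$ with
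\begin{equation}\label{eq:K}
\sigma^2K/8>(2^r+1)\ln(3K),
\end{equation}
and set $\Delta=K^r$ and $C=10r$.

\subsection{Expansion}

Let $F$ be a set of arcs. A vertex is \emph{exposed} in $F$ if it meets exactly one arc of $F$, or if it meets exactly two and both leave it downwards.

\begin{lem}\label{lem:expansion}
There is $\eps_0>0$ such that, for every $n$, some $(r,K,\Delta,n)$-tower has the following property: every set $F$ of at most $\eps_0n$ arcs has at least $|F|/C$ exposed vertices.
\end{lem}
\begin{proof}
Let $\eta=1/(12r)$, and let $V(F)$ be the set of vertices met by $F$. We first find a tower in which $|F|\leq(1+\eta)|V(F)|$ whenever $|F|\leq\eps_0n$. Choose all the $\Delta$-to-one maps uniformly and independently. Given fewer than $n/2$ of their values, any further value equals a prescribed vertex with probability at most $\Delta/(\Delta n-n/2)\leq2/n$. If the inequality fails, some $t$ vertices span $m=\lceil(1+\eta)t\rceil\leq\eps_0n$ arcs. The tower has at most $C_1n$ vertices, where $C_1=(r+1)\Delta^r$. If $2\mathrm eK\eps_0\leq1$, the probability of failure for a given $t$ is therefore at most
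\[
\binom{C_1n}{t}\binom{Kt^2}{m}\Big(\frac2n\Big)^m\leq\Big(\frac{\mathrm eC_1n}{t}\Big)^t\Big(\frac{2\mathrm eKt}{n}\Big)^{(1+\eta)t}\leq(C_2\eps_0^\eta)^t,
\]
where $C_2=\mathrm eC_1(2\mathrm eK)^{1+\eta}$. For small $\eps_0$, the sum over $t\geq1$ is less than $1$.

Fix such a tower, and view a set $F$ of at most $\eps_0n$ arcs as an undirected multigraph on $V(F)$. Let $x$ be the number of exposed vertices, and let $y$ be the sum of $\deg v-2$ over the vertices of degree at least $3$. Since $\sum_v(\deg v-2)=2|F|-2|V(F)|\leq2\eta|F|$, we have $y\leq x+2\eta|F|$.

Call a vertex \emph{plain} if it has degree $2$ and is not exposed. A trail cannot switch from ascending to descending at a plain vertex. So no cycle consists of plain vertices, and a trail whose interior vertices are plain has at most $2r$ arcs. Cutting $F$ at all other vertices splits it into such trails. Their number is half the sum of the degrees of the non-plain vertices, and this sum is at most $2x+3y$. Hence $|F|\leq r(2x+3y)\leq5rx+|F|/2$.
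\end{proof}

From now on, fix such a tower with $n$ large, and write $w=\eps_0n$. Let $\cone(v)$ be the set of arcs lying on descending paths from $v$. With $C_0=r(K\Delta)^r$, each cone has at most $C_0$ arcs, and each arc lies in $\cone(v)$ for at most $C_0$ vertices $v$.

\subsection{One prime}

Let $p\in\{2,3\}$, and let $\F$ be a field of characteristic $p$ with $K\leq|\F|\leq3K$. Choose distinct $s_1,\dots,s_K\in\F$. Set $U_0=\F$ and $U_j=U_{j-1}\times U_{j-1}$, and define $\rho_\kappa:U_j\to U_{j-1}$ by $\rho_\kappa(\alpha,\beta)=\alpha+s_\kappa\beta$. Each $\rho_\kappa$ is surjective, and $(\rho_\kappa,\rho_{\kappa'})$ is bijective for $\kappa\neq\kappa'$.

Each $v\in V_j$ carries a variable $y_v\in U_j$. Each arc $e=(v,\kappa)$ leaving $V_j$ carries a \emph{shift} $c_e\in U_{j-1}$ and the equation
\begin{equation}\label{eq:arc}
y_{v\kappa}-\rho_\kappa(y_v)=c_e.
\end{equation}
For $v\in V_j$ and $y\in U_j$, define $\enc_v(y):[K]^j\to\F$ by $\enc_v(y)=y$ if $j=0$, and otherwise by
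\[
\enc_v(y)(\kappa\omega)=\enc_{v\kappa}\big(\rho_\kappa(y)+c_{(v,\kappa)}\big)(\omega).
\]
Let $M^p_v$ be the image of $\enc_v$. For each $\omega$, the map $y\mapsto\enc_v(y)(\omega)$ is affine and surjective. If an assignment satisfies the equations of $\cone(v)$, then $\omega\mapsto y_{v\omega}$ equals $\enc_v(y_v)$, and so lies in $M_v^p$.

\begin{lem}\label{lem:shifts}
The shifts can be chosen so that the tower with alphabet $\F$ and label sets $M_v^p$ is $(\sigma/2)$-unpredictable.
\end{lem}
\begin{proof}
Suppose that the shifts below floor $i$ are fixed, and choose those of the arcs leaving $V_i$ uniformly and independently. Fix $y_v\in U_i$ for $v\in V_i$, and $g_{v'}:[K]^{i-1}\to\F$ for $v'\in V_{i-1}$. For each arc $(v,\kappa)$ leaving $V_i$, consider the fraction of strings $\omega$ with $\enc_v(y_v)(\kappa\omega)=g_{v\kappa}(\omega)$. These $K|V_i|$ fractions are independent, and each has mean $1/|\F|\leq\sigma/4$. By Hoeffding's inequality, their average exceeds $\sigma/2$ with probability at most $\exp(-\sigma^2K|V_i|/8)$. Since $K^{i-1}|V_{i-1}|\leq|V_i|$, there are at most $(3K)^{(2^r+1)|V_i|}$ choices of $(y,g)$. By~\eqref{eq:K}, some choice of shifts works for all of them.
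\end{proof}

Fix these shifts. We next describe what short derivations from~\eqref{eq:arc} say about the floor $V_0$. A \emph{combination} $\phi$ assigns a linear form $\phi_e$ on $U_{j-1}$ to each arc $e$ leaving $V_j$, for all $j\in[r]$. Its support is the set of arcs with $\phi_e\neq0$. It yields the equation $\partial\phi(y)=\phi(c)$, where
\[
\partial\phi(y)=\sum_{e=(v,\kappa)}\phi_e\big(y_{v\kappa}-\rho_\kappa(y_v)\big),\qquad\phi(c)=\sum_e\phi_e(c_e).
\]
By the two properties of the maps $\rho_\kappa$, the form $\partial\phi$ depends on $y_v$ for every $v$ exposed in $\supp\phi$.

Call $S\subseteq V_0$ \emph{small} if $|S|\leq w/(2C)$. For such $S$, let $D(S)$ be the set of combinations $\phi$ such that $|\supp\phi|\leq w$ and $\partial\phi$ depends only on the variables in $S$. Let $Z_p(S)$ be the union of their supports. For a set $E$ of arcs, let
\[
P_p(S,E)=\{a\in\F^S:\ \partial\phi(a)=\phi(c)\text{ for all }\phi\in D(S)\text{ with }\supp\phi\subseteq E\}.
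\]
For fixed $S$, this set depends only on $E\cap Z_p(S)$. It contains the restriction to $S$ of any solution of the equations of $E$.

\begin{lem}\label{lem:local}
Let $S\subseteq T$ be small and let $E$ be a set of arcs.
\begin{enumerate}
\item[(i)] $|Z_p(S)|\leq2C|S|$.
\item[(ii)] $P_p(T,E)$ is a nonempty affine space, and it projects onto $P_p(S,E)$.
\item[(iii)] If $E'\subseteq E$ and $|E'|\leq w$, each $a\in P_p(S,E)$ extends to an assignment of all the variables that satisfies the equations of $E'$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:expansion}, each $\phi\in D(S)$ has $|\supp\phi|\leq C|S|\leq w/2$. Hence $D(S)$ is a vector space. The same bound gives $D(\emptyset)=\{0\}$, so $\partial$ is injective on $D(S)$.

(i) Each arc of $Z_p(S)$ lies in the support of a uniform element of $D(S)$ with probability at least $1/2$, and this support never has more than $C|S|$ arcs.

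(ii) The equations defining $P_p(T,E)$ form a vector space, which does not contain $0=1$ because $\partial$ is injective. So they have a solution, and they include every affine equation valid on $P_p(T,E)$. The projection to $S$ is cut out by those that involve only $S$. These are exactly the equations defining $P_p(S,E)$.

(iii) Otherwise, $0=1$ is a linear combination of the equations of $E'$ and the equations $y_v=a_v$ for $v\in S$. The part coming from $E'$ is a combination $\phi\in D(S)$ supported in $E$ with $\partial\phi(a)\neq\phi(c)$, a contradiction.
\end{proof}

\subsection{Two primes}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Carry out the construction above for $p=2$ and $p=3$ on the same tower, and let $\Sigma$ be the product of the two fields. For $v\in V_j$, let $M_v$ consist of the maps $[K]^j\to\Sigma$ whose first component lies in $M_v^2$ \emph{or} whose second component lies in $M_v^3$. This defines a labelled tower. It is $\sigma$-unpredictable: by Lemma~\ref{lem:shifts}, the vertices whose chosen label satisfies the first alternative contribute at most $\sigma/2$ to the probability of agreement, and so do the others.

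Let $k=\lfloor w/(6CC_0^2)\rfloor$, so that sets of size at most $3k$ are small. A \emph{split} is a map $\tau$ from the vertices of the tower to $\{2,3\}$. Let $E_p(\tau)$ be the union of the cones of the vertices with $\tau(v)=p$. Define
\[
\cH=\bigcup_{\tau}\ \bigcup_{S\subseteq V_0,\ |S|\leq k}P_2(S,E_2(\tau))\times P_3(S,E_3(\tau)),
\]
viewed as a nonempty set of partial maps from $V_0$ to $\Sigma$. Fix $h=(a,b)\in\cH$, with domain $S$ and split $\tau$. If $N(v)\subseteq S$, then Lemma~\ref{lem:local}(iii), applied with $p=\tau(v)$ and $E'=\cone(v)$, shows that $h[v]\in M_v$. It remains to find the families $\lambda$ and $\nu$ for $h$.

We first move almost all vertices to the prime $2$. Let $\tau'(v)=\tau(v)$ if $\cone(v)$ meets $Z_2(S)$, and $\tau'(v)=2$ otherwise. Then $E_2(\tau')$ and $E_2(\tau)$ have the same intersection with $Z_2(S)$, so $a\in P_2(S,E_2(\tau'))$. Moreover, $E_3(\tau')$ is a subset of $E_3(\tau)$ with at most $2CkC_0^2\leq w$ arcs. So $b$ extends to a genuine solution $b^*$ of the characteristic-$3$ equations of $E_3(\tau')$.

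For $T\subseteq V_0$ with $|T|\leq2k$, set
\[
Q_T=\{a'|_T:\ a'\in P_2(S\cup T,E_2(\tau')),\ a'|_S=a\}.
\]
By Lemma~\ref{lem:local}(ii), these spaces satisfy the hypothesis of Lemma~\ref{lem:affine}. Hence the uniform distributions on $Q_T\times\{b^*|_T\}$ form a semidefinite $k$-family $\lambda_2$ with values in $\Z[1/2]$. It satisfies $\lambda_2(h)=1$, and the split $\tau'$ shows that $\supp\lambda_2\subseteq\cH$. Exchanging the two primes gives a family $\lambda_3$ with the same properties and values in $\Z[1/3]$.

Choose $m$ such that $2^m\lambda_2$ and $3^m\lambda_3$ take integer values, and integers $\alpha,\beta$ with $\alpha2^m+\beta3^m=1$. Then
\[
\lambda=\tfrac12(\lambda_2+\lambda_3)\qquad\text{and}\qquad\nu=\alpha2^m\lambda_2+\beta3^m\lambda_3
\]
are as required. So $\cH$ is a $k$-witness, and $k=\Omega(n)$.
\end{proof}

\section{Tori}\label{sec:tori}

We prove Theorem~\ref{thm:tori}. If $f_{v_r}(x_t)$ is often large, then it must be sensitive to some letter $a\in\Sigma$. We assign to each such letter the lowest floor at which this sensitivity can appear, and show that every possible position of that floor is unlikely.

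\subsection{Oscillations of letters}

Take a tower and functions as in Theorem~\ref{thm:tori}, for now with arbitrary $r$ and $\sigma$. Let $\zeta$ denote the random path together with $z_0,\dots,z_r$. For $a\in\Sigma$ and $t\in[0,1]^r$, define the following function of $\zeta$:
\[
O_a(t)=\osc_{\pi_0^{-1}(a)}f_{v_r}(x_t)\in[0,2].
\]

\begin{lem}\label{lem:O}
The following hold for all fixed $t,t'\in[0,1]^r$.
\begin{enumerate}
\item[(i)] $\sum_a\E O_a(t)\leq L$.
\item[(ii)] $\E f_{v_r}(x_t)^2\leq\sum_a\E O_a(t)^2$.
\item[(iii)] $|O_a(t)-O_a(t')|\leq2L\|t-t'\|_1$.
\item[(iv)] If $t_i=1$ and $t'_j=0$ for all $j\geq i$, then $\sum_a\E[O_a(t)O_a(t')]\leq(L^2+2rL)\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix everything except $z_0$. Then $f_{v_r}(x_t)$ is an $L$-Lipschitz function $G$ of $z_0\in\T^\Sigma$, and $O_a(t)=\osc_{\{a\}}G(z_0)$. So (i) follows from Lemma~\ref{lem:osc}. Since $f_{v_r}$ is balanced, $G$ has mean zero. By the Efron--Stein inequality, its variance is at most the sum over $a$ of its expected variance in the coordinate $a$ alone. This gives (ii). Part (iii) holds because $x_t$ and $x_{t'}$ are at distance at most $\|t-t'\|_1$.

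For (iv), write $\kappa=\kappa_i$ and $\omega=\kappa_{i-1}\cdots\kappa_1$. The \emph{upper data} consist of $v_r$ and of $\kappa_j,z_j$ for $j>i$. They determine $v_i$ and the $L$-Lipschitz function
\[
G(y)=f_{v_r}\Big(y\circ\pi_i+\sum_{j>i}t_j(z_j\circ\pi_j)\Big),\qquad y\in\T^{M_{v_i}}.
\]
Let $w_u$, for $u\in M_{v_i}$, be its weights from Lemma~\ref{lem:osc}. We have $O_a(t)=\osc_JG(y)$, where $J=\{u:u(\kappa\omega)=a\}$ and $y$ is $z_i$ plus a vector that does not depend on $z_i$. Averaging over $z_i$ alone therefore gives
\[
\E_{z_i}O_a(t)\leq\sum_{u:\,u(\kappa\omega)=a}w_u.
\]

On the other hand, $O_a(t')$ does not depend on $z_i$. The point $x_{t'}$ and its shifts along $\pi_0^{-1}(a)$ have the form $x'\circ\pi_{i-1}$, where $x'$ is given by the same formula on $M_{v_{i-1}}$. By~\eqref{eq:compat}, $O_a(t')\leq O'_a+2r\sigma$, where $O'_a$ is the corresponding oscillation of $f_{v_{i-1}}$. Let $w'_a$ be the mean of $O'_a$ over $z_0,\dots,z_{i-1}$. It depends only on $(v_{i-1},\omega)$, and $\sum_aw'_a\leq L$ by the proof of (i). Thus
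\begin{equation}\label{eq:decode}
\sum_a\E[O_a(t)O_a(t')]\leq\E\sum_{u\in M_{v_i}}w_u\,w'_{u(\kappa\omega)}+2rL\sigma.
\end{equation}

The vertex $v_i$ is uniform in $V_i$, and $(\kappa,\omega)$ is independent of the upper data. So in~\eqref{eq:decode} we may replace $w_u$ by its conditional mean $\bar w_u$ given $v_i$. For each $v\in V_i$, choose a random label $u_v$ that equals each $u$ with probability at least $\bar w_u/L$. Independently, for each $(v',\omega)$, choose a random letter $g_{v'}(\omega)$ that equals each $a$ with probability at least $w'_a/L$. The expected probability of the event $u_v(\kappa\omega)=g_{v\kappa}(\omega)$ is at least $L^{-2}$ times the expectation on the right of~\eqref{eq:decode}. It is at most $\sigma$ by unpredictability, and (iv) follows.
\end{proof}

\subsection{Hiding the floors}

We need a random increasing sequence whose subsequences do not reveal their positions. Such sequences are known; see~\cite{JSC}. We include a short proof. For a sequence $d$ and a set $J$ of indices, $d_J$ denotes the corresponding subsequence.

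\begin{lem}\label{lem:spread}
For all $s\in\N$ and $\eta>0$ there are $r$ and a random sequence $d_0<\dots<d_{2s}$ in $[r]$ such that, whenever $|J|=|J'|$, the laws of $d_J$ and $d_{J'}$ are within total variation distance $\eta$.
\end{lem}
\begin{proof}
Let $N$ be the number of pairs $(J,J')$ of equal size. A \emph{test} $\psi$ specifies, for each pair, a function $\psi_{J,J'}$ from the $|J|$-subsets of $[r]$ to $[0,1]$. Its payoff on $d$ is $\sum_{J,J'}(\psi_{J,J'}(d_J)-\psi_{J,J'}(d_{J'}))$. Round all values of a test down to multiples of $\eta/N$. If $r$ is large in terms of $s$ and $\eta$, Ramsey's theorem gives $2s+1$ elements on whose subsets each rounded function is constant. So every test has payoff at most $\eta$ on some $d$. Tests form a compact convex set and the payoff is linear in the test. By the minimax theorem, some random $d$ has expected payoff at most $\eta$ against all tests. The largest expected payoff is the sum of the $N$ total variation distances.
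\end{proof}

\subsection{Counting sensitive letters}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
Set
\[
\tau=\frac{\delta}{2L},\qquad D=\frac{2L}{\tau},\qquad m=\Big\lceil\frac{4L}{\tau}\Big\rceil,\qquad\beta=\frac{\delta}{32D}.
\]
Let $q_1,\dots,q_s$ be independent, each taking the value $i/m$ with probability proportional to $\beta^i$ for $0\leq i\leq m$. Choose $s$ so large that, with probability at least $1-\beta$, some $q_j$ equals $1$. Take $r$ and $d$ from Lemma~\ref{lem:spread} with $\eta=\beta/s$, with $d$ independent of $q$. Define $t$ by $t_{d_{2j-1}}=q_j$ for $j\in[s]$, all other entries being $0$. Thus $t$ lies in $\mathcal T=\{0,1/m,\dots,1\}^r$. Finally, choose $\sigma$ with $|\mathcal T|(L^2+2rL)\sigma\leq\beta D\tau^2$.

For $t'\in\mathcal T$, let $A(t')=\{a:O_a(t')>\tau\}$ and $A^+(t')=\{a:O_a(t')>\tau/2\}$. By Lemma~\ref{lem:O}(i),
\begin{equation}\label{eq:D}
\E_\zeta|A(t')|\leq\E_\zeta|A^+(t')|\leq D\qquad\text{for each }t'\in\mathcal T.
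\end{equation}
Lemma~\ref{lem:O}(i) and (ii) give $\E f_{v_r}(x_t)^2\leq\tau L+4\E|A(t)|$. So it suffices to prove that $\E|A(t)|\leq4\beta D=\delta/8$.

Let $\hgt(t')$ be the largest $j$ with $t'_j>0$, or $0$ if there is none. For $a\in\Sigma$, set
\[
c(a)=\min\{\hgt(t'):\ t'\in\mathcal T,\ a\in A(t')\},
\]
with $\min\emptyset=\infty$. This number depends on $\zeta$, but not on $d$ or $q$. If $a\in A(t)$, then $c(a)\leq\hgt(t)<d_{2s}$. So each $a\in A(t)$ falls into one of three classes, whose expected sizes we bound in turn.

\emph{Class 1: $c(a)<d_0$.} By~\eqref{eq:D}, the event that no $q_j$ equals $1$ contributes at most $\beta D$. Otherwise, fix $d$ and $q$, and take $i>d_0$ with $t_i=1$. Each letter in the class lies in $A(t)\cap A(t')$ for some $t'\in\mathcal T$ with $\hgt(t')<i$. By Lemma~\ref{lem:O}(iv), the expected number of such letters is at most $|\mathcal T|(L^2+2rL)\sigma/\tau^2\leq\beta D$.

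\emph{Class 2: $d_{2j-2}\leq c(a)<d_{2j}$ for some $j$ with $q_j=0$.} Fix $q$ and such a $j$, and let $J=\{2i-1:q_i>0\}$. Then $t$ is determined by $d_J$. Define
\[
\Psi(d_J,e)=\E_\zeta|\{a\in A(t):c(a)<e\}|\in[0,D].
\]
The contribution of $j$ is $\E\Psi(d_J,d_{2j})-\E\Psi(d_J,d_{2j-2})$. As $2j-1\notin J$, the indices $2j-2$ and $2j$ have the same position relative to $J$. By Lemma~\ref{lem:spread}, the contribution is at most $\eta D$. Summing over $j$ gives at most $\beta D$.

\emph{Class 3: $d_{2j-2}\leq c(a)<d_{2j}$ for some $j$ with $q_j>0$.} Fix $\zeta$, $d$, and $a$; this determines $j$. Lowering $q_j$ by $1/m$ is an injective operation on vectors $q$ with $q_j>0$, and it divides their probability by $\beta$. By Lemma~\ref{lem:O}(iii), it changes $O_a(t)$ by at most $\tau/2$. Hence
\[
\Pr_q[a\in A(t)\text{ and }q_j>0]\leq\beta\Pr_q[a\in A^+(t)].
\]
Summing over $a$ and using~\eqref{eq:D} gives at most $\beta D$.

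The three classes contribute at most $4\beta D$ in total, as required.
\end{proof}

\section{Fooling the hierarchy}\label{sec:fool}

As in~\cite{OAI}, we join the tori into one metric space and read the edges off the metric. There, the links between tori have length zero. We give them a positive length, so that each edge is justified by a bounded part of the tower, which the hierarchy can inspect.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let $\rho=1/(2\ell)$, $\alpha=(2b+1)/(2\ell)$, and $L=4/\rho$. For $\vartheta,\vartheta'\in\T$,
\begin{equation}\label{eq:circle}
\text{if $\vartheta'$ is within $\rho$ of $\vartheta+\alpha$, then }(\lfloor\ell\vartheta\rfloor,\lfloor\ell\vartheta'\rfloor)\text{ is an edge of }\Rot_{\ell,b}.
\end{equation}
Apply Theorem~\ref{thm:tori} to $L$ and $\delta/2$, and then Theorem~\ref{thm:tower} to the resulting $r$ and $\sigma$. We obtain a labelled tower with $|V_0|=n_0$, to be chosen below, and a witness $\cH$ of level $\Omega(n_0)$. All implied constants depend only on $\ell$ and $\delta$.

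\emph{The digraph.} Let $\Omega$ be the set of pairs $(v,x)$, where $v$ is a vertex of the tower and $x\in\T^{M_v}$. A \emph{route} is a finite sequence of moves of two kinds. One may move within a torus, at a cost equal to the distance. One may also cross a \emph{link} between $(v\kappa,x)$ and $(v,x\circ\pi_{(v,\kappa)})$, in either direction, at cost $\sigma/L$. Let $\dist$ be the infimum of the costs of routes, possibly infinite. The rotation $(v,x)+\vartheta=(v,x+\vartheta)$ preserves $\dist$.

Let $\Gamma$ consist of the points $(v,x)$ such that $v\in V_r$ and all coordinates of $x$ are multiples of $\rho/4$. Then $|\Gamma|=O(n_0)$, so we can choose $n_0=\Theta(n)$ with $|\Gamma|\leq\delta n/2$. Round the coordinates of the random point $(v_r,x_t)$ down to multiples of $\rho/4$, and let $\mu$ be the resulting distribution on $\Gamma$. The digraph $\X$ has $\lfloor\mu(y)n\rfloor$ or $\lceil\mu(y)n\rceil$ copies of each $y\in\Gamma$, with $n$ vertices in total. There is an edge from a copy of $y$ to a copy of $y'$ if $\dist(y+\alpha,y')<\rho$.

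A route of cost less than $\rho$ crosses fewer than $4/\sigma$ links. The tower has bounded degrees, each torus contains boundedly many points of $\Gamma$, and $\mu(y)\leq1/|V_r|=O(1/n)$. Hence $\X$ has bounded degrees.

\emph{Acceptance.} Give each copy of $(v,x)$ the set $N(v)$ and the rule $h\mapsto\lfloor\ell\,x(h[v])\rfloor$, with an arbitrary value if $h[v]\notin M_v$. For an edge from a copy of $y$ to a copy of $y'$, fix a route of cost less than $\rho$ from $y+\alpha$ to $y'$. Let $N$ be the union of the sets $N(v)$ over the tori it visits, so $|N|\leq(4/\sigma+1)K^r$. Let $h\in\cH$ have domain $N$. The evaluation $(v,x)\mapsto x(h[v])\in\T$ is defined along the whole route. It does not increase distances within a torus. It is unchanged across a link, because $\pi_{(v,\kappa)}(h[v])=h[v\kappa]$. So its value at $y'$ is within $\rho$ of its value at $y$ plus $\alpha$. By~\eqref{eq:circle} and Lemma~\ref{lem:transfer}, $\SSDA^k(\X,\Rot_{\ell,b})=\YES$ for some $k=\Omega(n)$. In particular, each vertex is in the domain of a partial homomorphism, so $\X$ is loopless.

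\emph{Independent sets.} Take a nonempty set of vertices that spans no edge, and let $I\subseteq\Gamma$ be the set of underlying points. Then $\dist(I+\alpha,I)\geq\rho$. For $y\in\Omega$, define
\[
\varphi(y)=\min\Big\{1,\max\Big\{0,\frac32-\frac{2\dist(y,I)}{\rho}\Big\}\Big\},\qquad f(y)=\varphi(y)-\varphi(y+\alpha).
\]
The function $f$ takes values in $[-1,1]$ and is $L$-Lipschitz for $\dist$. So its restrictions $f_v$ to the tori are $L$-Lipschitz and satisfy~\eqref{eq:compat}. They are balanced by construction. If $y$ is within $\rho/4$ of $I$, then $y+\alpha$ is at distance at least $3\rho/4$ from $I$, and so $f(y)=1$. Theorem~\ref{thm:tori} now gives $\mu(I)\leq\E f_{v_r}(x_t)^2\leq\delta/2$. The set therefore has at most $\mu(I)n+|\Gamma|\leq\delta n$ vertices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:walk}]
Fix $o\in V(\A)$. The lengths of the closed walks at $o$ are closed under addition and have greatest common divisor $p$. So there is $m\geq1$ such that every multiple of $p$ that is at least $m$ is such a length. Fix one closed walk for each of these lengths, and let $\ell=2(m+p)+1$.

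Consider a two-way infinite walk $(a_x,j_x)_{x\in\Z}$ in $\Rot_{\ell,1}\times\vec\C_p$, with $a_x\in\{0,\dots,\ell-1\}$. Call $x$ a \emph{wrap} if $a_x<a_{x-1}$. Consecutive wraps are at distance between $m+p$ and $\ell$. For each wrap, mark the first position $x$ at or after it with $j_x=0$. The distance between consecutive marks is a multiple of $p$ between $m$ and $\ell+p$. Fill each gap with the chosen closed walk of that length. This produces a two-way infinite walk in $\A$.

The vertex of this walk at position $x$ is a function of $j_x$ and $(a_{x-R},\dots,a_{x+R})$, where $R=\ell+2p$, and the function does not depend on $x$. Every finite walk in $\Rot_{\ell,1}$ extends in both directions. So this function is a homomorphism $\W_{2R+1}(\Rot_{\ell,1})\times\vec\C_p\to\A$.
\end{proof}

\section{Forests}\label{sec:forests}

Fix an odd $\ell\geq3$. For a set $B$ of vertices of a graph, let $\Col(B)$ be the set of homomorphisms from the subgraph induced by $B$ to $\C_\ell$. We call them \emph{colourings}. The \emph{marginal} on $B'\subseteq B$ of a function $\Col(B)\to\Q$ is obtained by summing over the colourings with a given restriction to $B'$. Functions indexed by a collection of sets are \emph{compatible} if they are related in this way whenever one set contains another.

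The set $B$ is \emph{$H$-closed} if it contains every path of length at most $H$ whose ends lie in $B$. Its components are then at distance greater than $H$ from each other. Intersections of $H$-closed sets are $H$-closed, so each set $S$ lies in a least one, $\cl_H(S)$. We say \emph{closed} for $3\ell$-closed.

In a rooted forest, a colouring is described by the colours of the roots and by one \emph{sign} for each other vertex $v$, namely the colour of $v$ minus that of its parent. The \emph{head} of a component of $B$ is its vertex of least depth.

\subsection{Reconstruction from marginals}

The next result plays the role of the realisation theorem for systems of shadows in~\cite{CZ}, with the added requirement that all weight stays on proper colourings. Its proof uses lexicographic elimination, in the spirit of the Alekhnovich--Razborov method~\cite{AR} as applied to colouring in~\cite{CdR,CGP}. We order signs instead of colours.

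\begin{prop}\label{prop:extension}
Let $F$ be the vertex set of a nonempty forest, let $\cB$ be the collection of its closed proper subsets, and let $\nu_B:\Col(B)\to\Q$, for $B\in\cB$, be compatible. Then some $\nu:\Col(F)\to\Q$ has marginal $\nu_B$ on every $B\in\cB$, satisfies
\[
\|\nu\|_\infty\leq2^{|\Col(F)|}\max_{B\in\cB}\|\nu_B\|_\infty,
\]
and is integer-valued if all the $\nu_B$ are.
\end{prop}
\begin{proof}
Join a new root to each component of the forest by a new path of length $3\ell$. Closed subsets of $F$ remain closed in the resulting tree. Give the root the colour $0$, so that colourings of the tree correspond to sign vectors. List the vertices by increasing depth, and order sign vectors lexicographically, with $+$ before $-$.

A \emph{run} is a path going away from the root, with at most $\ell-1$ vertices, all of sign $-$. For a closed $B\subseteq F$, a sign vector is \emph{$B$-canonical} if every vertex of sign $-$ starts a run that ends in $B$.

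\emph{Claim 1. Each colouring of $B$ has a unique $B$-canonical extension, which is its least extension.}

The colouring dictates the signs of the vertices of $B$ other than heads. Give all remaining vertices the sign $+$. The \emph{stem} of a head consists of the head and its $\ell-2$ nearest ancestors. As $B$ is closed, a stem meets $B$ only in its head. Process the heads by increasing depth. At a head $u$, turn to $-$ the signs of the $j$ deepest vertices of its stem, where $0\leq j\leq\ell-1$. This changes the colour of $u$ by $-2j$, so one choice of $j$ gives $u$ its prescribed colour. The stem of $u$ does not meet the path from the root to an earlier head, as otherwise the two heads would be within distance $2\ell$. So stems are disjoint, and earlier heads keep their colours. We obtain a $B$-canonical extension $\xi$.

Suppose that an extension $\xi'$ is smaller, and let $v$ be the first vertex where they differ. Then $v$ has sign $-$ in $\xi$, and so starts a run of $\xi$ ending at some $u\in B$. The two vectors agree on the ancestors of $v$. Hence the two colours of $u$ differ by $2j$, where $1\leq j\leq\ell-1$ is the number of signs $+$ that $\xi'$ has on the run. This is nonzero modulo $\ell$, a contradiction. The argument applies to any canonical extension, which proves uniqueness.

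\emph{Claim 2. A sign vector that is $B_1$-canonical and $B_2$-canonical is $(B_1\cap B_2)$-canonical.}

Let $v$ have sign $-$, and take runs from $v$ to $u_1\in B_1$ and to $u_2\in B_2$. By symmetry, assume that $u_2$ is not a proper descendant of $u_1$. There is a run from $u_1$ to some $u_2'\in B_2$. The path from $u_2$ to $u_2'$ passes through $u_1$ and has length at most $3\ell$. As $B_2$ is closed, $u_1\in B_1\cap B_2$. This proves the claim.

By Claim 1, we may identify $\Col(F)$ with the ordered set of $F$-canonical sign vectors. It includes all $B$-canonical vectors. By Claim 2, each $a\in\Col(F)$ is $B$-canonical for a least closed set $B=B(a)$. For each $a$, impose the equation $\nu(a)=0$ if $B(a)=F$, and otherwise the equation
\begin{equation}\label{eq:tri}
\sum_{a'\in\Col(F):\ a'|_{B(a)}=a|_{B(a)}}\nu(a')=\nu_{B(a)}(a|_{B(a)}).
\end{equation}
By Claim 1, $a$ is the least colouring in this sum. So the system is unitriangular with coefficients in $\{0,1\}$. Back substitution shows that its solution has the stated bound and integrality.

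Finally, fix $B\in\cB$, and let $\theta$ be the marginal of $\nu$ on $B$ minus $\nu_B$. Suppose that $\theta\neq0$, and let $a$ be the greatest $B$-canonical vector with $\theta(a|_B)\neq0$. We have $B(a)\subseteq B$. By~\eqref{eq:tri} and compatibility, $\theta$ sums to zero over the colourings of $B$ that agree with $a$ on $B(a)$. Apart from $a|_B$, each of these has a canonical extension greater than $a$, so $\theta$ vanishes on it. Thus $\theta(a|_B)=0$, a contradiction.
\end{proof}

\subsection{Almost compatible distributions}

\begin{lem}\label{lem:closure}
In a graph of girth greater than $H(s+1)$, if $|S|\leq s$, then $\cl_H(S)$ has at most $Hs$ vertices and induces a forest with at most $s$ components.
\end{lem}
\begin{proof}
Start with $B=S$. While $B$ is not $H$-closed, add a path of length at most $H$ with ends in $B$ and nonempty interior outside $B$. As long as $|B|\leq Hs$, the girth forces its ends to lie in different components of $B$. So each step lowers the number of components and adds fewer than $H$ vertices, and there are fewer than $s$ steps. The final set is too small to contain a cycle.
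\end{proof}

\begin{lem}\label{lem:mixing}
Let $H\geq3\ell$, and let $B$ be an $H$-closed set with at most $s$ components in a forest. The restriction to $B$ of a uniform colouring of the forest takes each value in $\Col(B)$ with probability at least $2^{-\ell|B|}$. Its law is within total variation distance $s\eta_H$ of the uniform distribution on $\Col(B)$, where $\eta_H=\ell\cos(\pi/\ell)^{\lfloor H/2\rfloor}$.
\end{lem}
\begin{proof}
Root each tree of the forest, in $B$ if possible. In a uniform colouring, root colours and signs are uniform and independent. Reveal the components of $B$ by increasing depth of their heads, and consider the component with head $u$. The signs of its other vertices do not affect earlier components. If $u$ is a root, neither does its colour.

If $u$ is not a root, it has depth greater than $H$. Then the last $\lfloor H/2\rfloor$ signs on the path from the root to $u$ do not affect earlier components, as otherwise an earlier head would be within distance $H$ of $u$. Since $\lfloor H/2\rfloor\geq\ell-1$, the sum of these signs takes each value in $\Z_\ell$ with probability at least $2^{1-\ell}$. It is within $\eta_H$ of uniform, because the nontrivial eigenvalues of the random walk on $\C_\ell$ have modulus at most $\cos(\pi/\ell)$.

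In both cases, conditionally on the earlier components, the colour of $u$ obeys these two bounds, and the other signs of its component are uniform and independent of it. Both statements follow by multiplying the lower bounds and adding the errors.
\end{proof}

\subsection{Graphs of large girth}

\begin{thm*}[Theorem~\ref{thm:girth} restated]
Fix an odd $\ell\geq3$. For each $k\geq2$ there is $g=2^{O(k)}$ such that $\BA^k(\X,\C_\ell)=\YES$ for every graph $\X$ of girth greater than $g$.
\end{thm*}
\begin{proof}
Let $m=3\ell k$ and $\Lambda=2^{\ell^m}$. Let $H\geq3\ell$ be least with
\begin{equation}\label{eq:H}
m^2\Lambda^m\eta_H<2^{-\ell m},
\end{equation}
and set $g=H(m+1)$. For fixed $\ell$ we have $H=O(m\ell^m)$, so $g=2^{O(k)}$. Let $\X$ have girth greater than $g$, and let $\mathcal C$ be the collection of its closed sets of size at most $m$. Each $B\in\mathcal C$ induces a forest, and a subset of $B$ is closed in this forest exactly when it is closed in $\X$.

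Starting from $\nu_\emptyset=1$ and applying Proposition~\ref{prop:extension} by induction on $|B|$, we obtain compatible functions $\nu_B:\Col(B)\to\Z$ for $B\in\mathcal C$.

We next construct compatible functions $\lambda_B$ that are strictly positive. Let $\alpha_B$ be the marginal on $B$ of the uniform distribution on $\Col(\cl_H(B))$. By Lemmas~\ref{lem:closure} and~\ref{lem:mixing}, the latter applied with $3\ell$ in place of $H$, we have $\alpha_B\geq2^{-\ell m}$ on $\Col(B)$. If $B'\subseteq B$ are in $\mathcal C$, then $\cl_H(B')$ is an $H$-closed subset of the forest $\cl_H(B)$ with at most $m$ components. By Lemma~\ref{lem:mixing}, the marginal $\alpha_{B,B'}$ of $\alpha_B$ on $B'$ satisfies
\[
\|\alpha_{B,B'}-\alpha_{B'}\|_\infty\leq m\eta_H.
\]
Set $\lambda_\emptyset=1$, and suppose that compatible $\lambda_{B'}$ have been defined for the closed proper subsets $B'$ of $B$. The differences $\lambda_{B'}-\alpha_{B,B'}$ are compatible. Let $\theta$ be the function that Proposition~\ref{prop:extension} provides for them, and set $\lambda_B=\alpha_B+\theta$. Its marginal on each $B'$ is $\lambda_{B'}$.

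Let $e_j$ be the maximum of $\|\lambda_B-\alpha_B\|_\infty$ over the sets $B\in\mathcal C$ with $|B|\leq j$. Then $e_0=0$ and $e_j\leq\Lambda(e_{j-1}+m\eta_H)$, so $e_m\leq m^2\Lambda^m\eta_H$. By~\eqref{eq:H}, each $\lambda_B$ is positive on all of $\Col(B)$.

If $|S|\leq k$, then $B=\cl_{3\ell}(S)$ lies in $\mathcal C$ by Lemma~\ref{lem:closure}. On maps with domain $S$, define $\lambda$ and $\nu$ as the marginals of $\lambda_B$ and $\nu_B$. Since closure is monotone, these are $k$-families. The first is nonnegative and the second is integral. A map with domain $S$ lies in $\supp\lambda$ exactly when it extends to a colouring of $B$. Hence $\supp\lambda$ consists of partial homomorphisms and contains $\supp\nu$, and so $\BA^k(\X,\C_\ell)=\YES$.
\end{proof}

\end{document}
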